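\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newtheorem{conj}[thm]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\nrm}[1]{\|#1\|_{*}}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ent}{ent}

\begin{document}

\title{Uniqueness and decay of correlations in the two-dimensional\\ one-component plasma for $\beta<2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
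We study the two-dimensional one-component plasma at inverse temperature $0<\beta<2$, where $\beta=2$ is the Ginibre ensemble. We prove a Poincar\'e inequality that is uniform in the number of particles and survives a small local perturbation of the energy applied everywhere in the system. One step of the proof resembles the block averaging of Henderson and Menz. We deduce that the free energy functional of Lebl\'e and Serfaty has exactly one minimizer. Hence the microscopic point process, seen from a typical point, has a thermodynamic limit, and up to dilation this limit does not depend on the confining potential. Finally, we show that the limit is isotropic and mixing, and that its correlations decay at least algebraically.
\end{abstract}

\section{Introduction}\label{s_intro}

This article concerns the two-dimensional one-component plasma. It consists of $N$ equal point charges in the plane that repel each other logarithmically and are held together by a neutralizing background. At inverse temperature $\beta$ it is described by a Gibbs measure $\mu_N$, defined in Section~\ref{s_setting}. For $\beta=2$ this is the law of the eigenvalues of a Ginibre matrix, and the limit $N\to\infty$ can be computed exactly~\cite{Gin,Jan}. For general $\beta$, much has been learned in the last decade. There are central limit theorems~\cite{BBNY,LS18}, local laws down to the microscopic scale~\cite{AS}, and a proof of hyperuniformity~\cite{Leb21}. Infinite-volume limits exist along subsequences~\cite{AS}, and they satisfy DLR equations and are translation invariant~\cite{Leb24}.

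These results do not say whether there is only one limit. Simulations indicate that the plasma is a fluid until $\beta$ is about $140$~\cite{CLWH}. In a fluid phase one expects the following three properties:
\begin{enumerate}
\item The finite-volume Gibbs measures satisfy a Poincar\'e inequality (PI), uniformly in the system size.
\item The free energy has a single minimizer, to which the finite systems converge.
\item The correlations of the limit decay.
\end{enumerate}
For lattice systems with finite-range interaction, a PI that is also uniform in the boundary condition implies the other two properties~\cite{SZ}. Henderson and Menz~\cite{HM} extended this to unbounded spins whose interaction decays algebraically, of order larger than twice the dimension. Here we prove all three properties for the plasma, whose interaction does not decay at all, for every $0<\beta<2$.

We begin with property (2). Lebl\'e and Serfaty~\cite{LS} proved that the microscopic behavior of the plasma is governed by a free energy functional on stationary point processes. This functional is affine, so there is no strict convexity from which to read off uniqueness. Whether its minimizer is unique, even at very high temperature, is one of the basic open questions on Coulomb gases (see~\cite{LS,Ser} and the survey~\cite{Lew}). For the one-dimensional log-gas it was answered by Erbar, Huesmann and Lebl\'e~\cite{EHL}, and Boursier~\cite{Bou} obtained the thermodynamic limit and decay of correlations for one-dimensional Riesz gases. Both arguments use the convexity of the energy in the ordered positions of the particles, which has no analogue in the plane.

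Property (3) is a weak form of Debye screening. Exponential screening has been proved by cluster expansions in a high-temperature regime, for regularized three-dimensional systems~\cite{BF,Imb} and for the two-dimensional two-component gas~\cite{Yan}. To our knowledge, neither (2) nor (3) was known for the planar one-component plasma at any fixed $\beta\in(0,2)$.

Property (1) is our tool. It starts from Schoenberg's theorem that $|x-y|^\beta$ is conditionally negative definite for $\beta\le2$~\cite{Sch}. The passage from such a sign condition to a spectral gap is known in other settings. It appears in the Bochner method of~\cite{BCDP,KKO} and in the theory of log-concave, or Lorentzian, polynomials~\cite{Opp,ALOV,BH}. In particular, Anari, Liu, Oveis Gharan and Vinzant~\cite{ALOV} treat fractional powers of determinantal measures on finite sets, which is the discrete counterpart of our PI for the unperturbed plasma. Among recent works, G\"obel et al.~\cite{GJMPPS} derive uniqueness and mixing from a spectral gap for short-range repulsive potentials. Rosenzweig~\cite{Ros} proves uniform logarithmic Sobolev inequalities for the planar Coulomb gas in the diffusive regime, where $\beta$ is of order $1/N$ in our normalization.

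A PI for the plasma itself does not exclude a second minimizer, since the finite systems might select one phase among several. Our new step is to show that the PI persists when a small multiple of an arbitrary smooth local observable is added to the energy at every location. The total size of this perturbation is of order $N$. To control it we use an averaging similar to that of~\cite{HM}: we estimate the Bochner form on one block, and then average over all positions of the block, so that the good term dominates uniformly in the volume. A second averaging, over the positions of a block on a circle, turns the PI into pointwise decay of correlations.

Our results have three limitations. The method stops at $\beta=2$. The rate of decay that we obtain is far from the exponential one that is expected. Finally, we prove convergence of the local point process at all but a vanishing fraction of the points of the droplet, and not at every prescribed point.

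\section{Main Results}\label{s_results}

\subsection{Setting}\label{s_setting}

Let $\cX$ be the space of locally finite sums of Dirac masses on $\R^2$, with the vague topology, and write $\langle f,X\rangle=\int f\,dX$. A rigid motion of the plane acts on $\cX$ by moving every point. We use the translations $\theta_ay=y-a$ and the rotations $R_\varphi$ about the origin. The closed disk with center $a$ and radius $r$ is $B(a,r)$, and $B_r=B(0,r)$. A point process is a probability measure $P$ on $\cX$, and $P(F)$ is the expectation of $F$.

Let $N\geq2$ and let $U:\R^2\to\R$ be measurable with
\begin{equation}\label{e_U}
\int(1+|x|)^{\beta N}e^{-U(x)}\,dx<\infty .
\end{equation}
The Gibbs measure of the Coulomb gas in the potential $U$ is
\begin{equation}\label{e_gibbs}
d\mu_N^U=\frac1Z\prod_{i<j}|x_i-x_j|^\beta\prod_{i}e^{-U(x_i)}\,dx_1\cdots dx_N ,
\end{equation}
and the associated configuration is $X_N=\sum_i\delta_{x_i}$. The one-component plasma $\mu_N$ is the case $U(x)=\beta|x|^2/2$. Its particles fill the disk $D_N=B_{\sqrt N}$ with density $1/\pi$.

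We work with the class $\cS$ of smooth local observables
\begin{equation}\label{e_S}
F(X)=\Phi\big(\langle f_1,X\rangle,\dots,\langle f_k,X\rangle\big).
\end{equation}
Here $f_1,\dots,f_k\in C_c^\infty(\R^2)$, and $\Phi$ is smooth and bounded together with each of its derivatives. We always let $r$ denote a radius such that all $f_j$ are supported in $B_r$. The class $\cS$ is an algebra of bounded continuous functions and is invariant under rigid motions. It contains $\cos\langle f,X\rangle$ and $\sin\langle f,X\rangle$. Hence it determines point processes and is dense in $L^2(P)$ for every $P$. For a function $G$ on $\cX$ we set
\[
\Gamma(G)(X)=\int\big(G(X)-G(X-\delta_x)\big)^2\,X(dx).
\]

Next we recall the large deviation principle of~\cite{LS}, which is the only result on Coulomb gases that we use. Let $U(x)=\frac\beta2NV(x/\sqrt N)$. We call $V$ admissible if it satisfies the growth and regularity hypotheses of~\cite[Theorem~1]{LS}. Its equilibrium measure then has a compact support $\Sigma$ and a density $m(x)$. The potential $V(x)=|x|^2$ is admissible, with $\Sigma=B_1$ and $m=1/\pi$. Let $\lambda$ be the uniform probability measure on $\Sigma$. The tagged empirical field is the random probability measure
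\[
\cE_N=\int_\Sigma\delta_{(x,\;\theta_{\sqrt Nx}X_N)}\,\lambda(dx)
\]
on $\Sigma\times\cX$. The free energy of a stationary point process $P$ in a background of density $m$ is
\[
\cF_\beta^m(P)=\frac\beta2\,\W_m(P)+\ent(P).
\]
Here $\W_m$ is the renormalized Coulomb energy per unit area and $\ent$ is the specific relative entropy with respect to the Poisson process, both as defined in~\cite{LS}. We need only the following facts about them.

\begin{thm}[Lebl\'e and Serfaty~\cite{LS}]\label{t_LS}
Let $\beta>0$.
\begin{enumerate}
\item[(a)] On the set of stationary point processes, $\W_m$ and $\ent$ are affine, lower semicontinuous and bounded below. The functional $\cF^m_\beta$ is not identically infinite and has compact sublevel sets. It is finite only at processes of intensity $m$. The minimizers for different values of $m$ correspond to each other under dilation.
\item[(b)] If $V$ is admissible, the law of $\cE_N$ satisfies a large deviation principle at speed $N$ with a good rate function. The zeros of the rate function are exactly the measures $\lambda(dx)P^x(dX)$ such that $P^x$ minimizes $\cF_\beta^{m(x)}$ for almost every $x$.
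\end{enumerate}
\end{thm}

From now on we write $\cF_\beta=\cF_\beta^{1/\pi}$ and $\W=\W_{1/\pi}$.

\subsection{Main Results}

The first result is the uniform PI. Given $F\in\cS$ and a compactly supported measurable function $b:\R^2\to[-1,1]$, we define the extensive observable $A_b$ and the perturbed Gibbs measure $\mu_{N,t}$ by
\begin{equation}\label{e_tilt}
A_b(X)=\int b(a)\,F(\theta_aX)\,da,\qquad d\mu_{N,t}=\frac{1}{Z_t}\,e^{tA_b(X_N)}\,d\mu_N^U .
\end{equation}

\begin{thm}\label{t_pi}
Let $0<\beta<2$ and $F\in\cS$. There is $t_0>0$, depending only on $\beta$ and $F$, with the following property. For all $N$, $U$ and $b$ as above, all $|t|\le t_0$, and every bounded measurable $G:\cX\to\R$,
\begin{equation}\label{e_pi}
\var_{\mu_{N,t}}\big(G(X_N)\big)\le\E_{\mu_{N,t}}\big[\Gamma(G)(X_N)\big].
\end{equation}
\end{thm}

Our main result states that there is no phase coexistence for $\beta<2$.

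\begin{thm}\label{t_main}
Let $0<\beta<2$. The free energy $\cF_\beta$ has exactly one minimizer $P_\beta$. It is ergodic and invariant under rotations. Moreover, for every $F\in\cS$,
\begin{equation}\label{e_local}
\lim_{N\to\infty}\frac1{|D_N|}\int_{D_N}\Big|\E_{\mu_N}\big[F(\theta_aX_N)\big]-P_\beta(F)\Big|\,da=0 .
\end{equation}
\end{thm}

The absolute value in~\eqref{e_local} is inside the integral. So the process seen from $a$ is close to $P_\beta$ for most individual points $a$, and not only on average. The third result says that $P_\beta$ is a fluid.

\begin{thm}\label{t_decay}
Let $0<\beta<2$ and $F,G\in\cS$. Then
\begin{equation}\label{e_pi_inf}
\var_{P_\beta}(G)\le P_\beta\big(\Gamma(G)\big),
\end{equation}
and there is a constant $C$, depending on $F$ and $G$, such that
\begin{equation}\label{e_decay}
\int_{\R^2}\cov_{P_\beta}(F,G\circ\theta_x)^2\,dx\le C
\qquad\text{and}\qquad
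\big|\cov_{P_\beta}(F,G\circ\theta_x)\big|\le\frac{C}{(1+|x|)^{1/2}} .
\end{equation}
In particular, $P_\beta$ is mixing.
\end{thm}

\begin{rem}
The restriction on $\beta$ comes from the identity~\eqref{e_schoenberg} below. Its constant tends to zero as $\beta\uparrow2$. At $\beta=2$ the form in~\eqref{e_schoenberg} equals $-2|\int xu(x)\,dx|^2$. This still gives~\eqref{e_pi} for $t=0$, but it is too degenerate to absorb a perturbation. For $\beta>2$ the form is no longer nonpositive.
\end{rem}

Two consequences of uniqueness follow at once. The first is universality with respect to the potential, and the second is the absence of a first-order transition.

\begin{cor}\label{c_univ}
Let $0<\beta<2$, and let $P_\beta^m$ be the dilation of $P_\beta$ that has intensity $m$.
\begin{enumerate}
\item[(a)] For every admissible $V$, the field $\cE_N$ converges in probability to $\lambda(dx)P_\beta^{m(x)}(dX)$.
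\item[(b)] On $(0,2)$, the map $\beta\mapsto P_\beta$ is weakly continuous and $p(\beta)=\min\cF_\beta$ is continuously differentiable.
\end{enumerate}
\end{cor}

\begin{proof}[Proof of Corollary~\ref{c_univ}]
By uniqueness, the good rate function of Theorem~\ref{t_LS} has a single zero. This gives (a).

For (b), note that $p$ is finite and concave, and that $\frac12\W(P_\beta)$ is a supergradient of $p$ at $\beta$. Let $\beta_n\to\beta$ in $(0,2)$. Supergradients are locally bounded, so
\[
\cF_\beta(P_{\beta_n})=p(\beta_n)+\tfrac12(\beta-\beta_n)\W(P_{\beta_n})\longrightarrow p(\beta).
\]
Compactness, lower semicontinuity and uniqueness give $P_{\beta_n}\to P_\beta$. The two summands of $\cF_\beta$ are lower semicontinuous and their sum converges, so $\W(P_{\beta_n})\to\W(P_\beta)$. A concave function with a continuous choice of supergradients is continuously differentiable.
\end{proof}

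\begin{rem}
Part (a) applies equally to any other large deviation principle whose rate function vanishes exactly at the minimizers. One example is the local principle of Armstrong and Serfaty~\cite{AS}, in which the average is taken over a small window in the bulk.
\end{rem}

Theorem~\ref{t_decay} is a first step toward Debye screening, which in the present setting reads as follows.

\begin{conj}
For $0<\beta<2$ and $F,G\in\cS$, the covariance in~\eqref{e_decay} decays exponentially in $|x|$.
\end{conj}

\paragraph{Outline of article:}
Section~\ref{s_pi} contains the proof of Theorem~\ref{t_pi}. In Section~\ref{s_unique} we combine it with Theorem~\ref{t_LS} to prove Theorem~\ref{t_main}. Theorem~\ref{t_decay} is proved in Section~\ref{s_decay}.

\section{Proof of Theorem~\ref{t_pi}: The uniform Poincar\'e inequality by block averaging}\label{s_pi}

We first reduce the PI to a sign condition on a kernel that involves only two particles. We then check this condition, uniformly in the positions of the other particles, by block averaging. Two auxiliary lemmas are proved in Section~\ref{ss_aux}.

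\begin{rem}[Notation]
The symbol $\lesssim$ denotes an inequality up to a constant that depends only on $\beta$ and on the observables in $\cS$ under consideration. We set $\hat u(\xi)=\int e^{-i\xi\cdot x}u(x)\,dx$ and $\langle\xi\rangle=(1+|\xi|^2)^{1/2}$. For $u\in L^1(\R^2)$ we use the negative Sobolev norm
\[
\nrm{u}^2=\int|\hat u(\xi)|^2\langle\xi\rangle^{-2-\beta}\,d\xi .
\]
\end{rem}

\subsection{Proof of Theorem~\ref{t_pi}}

\subsubsection*{Reduction to two particles}

Let $E_i$ denote the conditional expectation given all coordinates except $x_i$. The following criterion is a continuum version of the local-to-global principle of~\cite{Opp,ALOV}. We prove it by a Bochner identity, in the spirit of~\cite{BCDP}.

\begin{lem}\label{l_bochner}
Let $\mu$ be a symmetric probability measure on $(\R^2)^N$ with an almost everywhere positive density. Suppose that for almost every $(x_3,\dots,x_N)$, the conditional law $\nu$ of $(x,y)=(x_1,x_2)$ satisfies
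\begin{equation}\label{e_negcor}
\E_\nu[g(x)g(y)]\le0\qquad\text{for all bounded $g$ with }\E_\nu[g(x)]=0 .
\end{equation}
Then every bounded symmetric function $G$ satisfies $\var_\mu(G)\le\sum_i\E_\mu[(G-E_iG)^2]$.
\end{lem}

\begin{proof}
The operator $L=\sum_i(1-E_i)$ is bounded, self-adjoint and nonnegative on the symmetric functions in $L^2(\mu)$. Each $1-E_i$ is a projection, so by symmetry
\begin{equation}\label{e_bochner}
\E_\mu[(LG)^2]=\E_\mu[G\,LG]+N(N-1)\,\E_\mu\big[(G-E_1G)(G-E_2G)\big].
\end{equation}
We claim that the last term is nonnegative. Fix $x_3,\dots,x_N$ and subtract a constant from $G$ so that $\E_\nu[G]=0$. By symmetry there is one bounded function $g$ with $E_1G=g(y)$ and $E_2G=g(x)$. It has mean zero, and $\E_\nu[Gg(x)]=\E_\nu[Gg(y)]=\E_\nu[g(x)^2]$. Expanding both sides shows that
\[
\E_\nu\big[(G-g(y))(G-g(x))\big]=\E_\nu\big[(G-g(x)-g(y))^2\big]-\E_\nu[g(x)g(y)] .
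\]
The right side is nonnegative by~\eqref{e_negcor}, which proves the claim.

Bounded functions are dense, so $L^2\ge L$, and the spectrum of $L$ lies in $\{0\}\cup[1,\infty)$. If $LG=0$, then $G=E_iG$ for every $i$. Since $\mu$ is equivalent to Lebesgue measure, this forces $G$ to be constant. Hence $\var_\mu(G)\le\E_\mu[G\,LG]$, which is the assertion.
\end{proof}

The function $G(X_N-\delta_{x_i})$ does not depend on $x_i$. Therefore
\[
\E_\mu[(G-E_iG)^2]\le\E_\mu\big[(G(X_N)-G(X_N-\delta_{x_i}))^2\big],
\]
and Theorem~\ref{t_pi} follows once we verify~\eqref{e_negcor} for $\mu=\mu_{N,t}$.

Fix $Y=\delta_{x_3}+\dots+\delta_{x_N}$ and define
\begin{align*}
w(x,y)&=A_b(Y+\delta_x+\delta_y)-A_b(Y+\delta_x)-A_b(Y+\delta_y)+A_b(Y),\\
h(x)&=e^{-U(x)+tA_b(Y+\delta_x)}\prod_{l\ge3}|x-x_l|^\beta .
\end{align*}
Then $\nu$ has a density proportional to $K(x,y)h(x)h(y)$, where
\begin{equation}\label{e_K}
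K(x,y)=|x-y|^\beta e^{tw(x,y)} .
\end{equation}
The potential $U$ and the whole Coulomb field of $Y$ have gone into $h$. About $h$ we use only that $h>0$ almost everywhere and that $\int(1+|x|^\beta)h\,dx<\infty$, which follows from~\eqref{e_U}.

The function $w$ is symmetric. It is the integral over $a$ of $b(a)$ times the corresponding second difference of $F\circ\theta_a$. That second difference vanishes unless both $x$ and $y$ lie in $B(a,r)$. By~\eqref{e_S}, its derivatives in $(x,y)$ of any fixed order are bounded uniformly in $Y$ and $a$. Hence $w$ is smooth, and
\begin{equation}\label{e_w}
w(x,y)=0\quad\text{for }|x-y|>2r,\qquad \|w\|_{C^8(\R^4)}\lesssim1 ,
\end{equation}
uniformly in $N$, $Y$ and $b$. The main step of the proof is the following statement.

\begin{prop}\label{p_negative}
There is $t_0>0$, depending only on $\beta$ and $F$, such that for $|t|\le t_0$
\[
\iint K(x,y)u(x)u(y)\,dx\,dy\le0
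\]
for every real function $u$ with $\int(1+|x|^\beta)|u|\,dx<\infty$ and $\int u\,dx=0$.
\end{prop}

Proposition~\ref{p_negative} implies~\eqref{e_negcor}. Indeed, let $g$ be bounded with $\E_\nu[g(x)]=0$. Choose the constant $c$ so that $u=(g+c)h$ has integral zero. Then
\[
0\ge\E_\nu\big[(g(x)+c)(g(y)+c)\big]=\E_\nu[g(x)g(y)]+c^2\geq\E_\nu[g(x)g(y)] .
\]

\subsubsection*{The idea of the proof}

Consider first $t=0$. For $0<\beta<2$, scaling and rotation invariance give
\[
|z|^\beta=c_\beta\int\big(1-\cos(\xi\cdot z)\big)|\xi|^{-2-\beta}\,d\xi
\]
with $0<c_\beta<\infty$. Let $u$ be as in Proposition~\ref{p_negative}. Its moment condition justifies the use of Fubini's theorem, and $\int u\,dx=0$ removes the constant term. We obtain
\begin{equation}\label{e_schoenberg}
\iint|x-y|^\beta u(x)u(y)\,dx\,dy=-c_\beta\int|\hat u(\xi)|^2|\xi|^{-2-\beta}\,d\xi\le-c_\beta\nrm{u}^2 .
\end{equation}
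This proves the proposition for $t=0$, with the term $c_\beta\nrm u^2$ to spare. For $t\ne0$ we have to absorb the kernel $|x-y|^\beta(e^{tw}-1)$ into this term, with a constant that does not see the size of the system.

\subsubsection*{Comparison with the work of Henderson and Menz}

In~\cite{HM}, a Bochner identity is restricted to a block of the lattice. For a single block decomposition, the terms that cross the boundaries are too large to be absorbed. After averaging over the position of the block they are dominated by the bulk term, uniformly in the volume. The theorems of~\cite{HM} do not apply to the plasma, since the mixed second derivatives of its Hamiltonian decay only like $|x-y|^{-2}$. Our argument has a similar averaging step.

Our bulk term is $\nrm u^2$. The perturbation is local, so it is natural to cut $u$ into blocks. A fixed decomposition with sharp boundaries fails, because multiplication by the indicator of a block is unbounded for $\nrm{\cdot}$. We therefore use a smooth block and average over all its positions. As in~\cite{HM}, we need one estimate on a single block and one that counts how much the blocks contribute in total.

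\subsubsection*{Block averaging and conclusion of the proof}

Fix a nonnegative $\chi\in C_c^\infty(\R^2)$ that is positive on $B_{2r}$, and let $\chi_a(x)=\chi(x-a)$.

\begin{lem}[Block estimate]\label{l_block}
For every smooth function $\eta$ on $\R^4$, every $a\in\R^2$ and every $u\in L^1(\R^2)$,
\[
\left|\iint|x-y|^\beta\eta(x,y)\,(\chi_au)(x)\,(\chi_au)(y)\,dx\,dy\right|\lesssim\|\eta\|_{C^8}\,\nrm{\chi_au}^2 .
\]
\end{lem}

\begin{lem}[Average over blocks]\label{l_average}
For every $u\in L^1(\R^2)$ we have $\int\nrm{\chi_au}^2\,da\lesssim\nrm{u}^2$.
\end{lem}

\begin{proof}[Proof of Proposition~\ref{p_negative}]
The weight with which a pair $(x,y)$ occurs in the average over blocks is
\[
q(x-y)=\int\chi_a(x)\chi_a(y)\,da .
\]
The function $q$ is smooth, and it is positive on $B_{4r}$. Define
\[
\eta(x,y)=\frac{e^{tw(x,y)}-1}{q(x-y)}\quad\text{for }|x-y|<4r,
\]
and $\eta(x,y)=0$ otherwise. By~\eqref{e_w}, the function $\eta$ is smooth and $\|\eta\|_{C^8}\lesssim|t|$ for $|t|\le1$. Moreover,
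\[
K(x,y)=|x-y|^\beta+\int|x-y|^\beta\eta(x,y)\chi_a(x)\chi_a(y)\,da .
\]
We integrate this identity against $u(x)u(y)$. Using~\eqref{e_schoenberg} for the first term, and Lemmas~\ref{l_block} and~\ref{l_average} for the second, we get
\[
\iint K(x,y)u(x)u(y)\,dx\,dy\le\big(-c_\beta+C|t|\big)\nrm u^2 .
\]
The constant $C$ depends only on $\beta$ and $F$. The choice $t_0=\min\{1,c_\beta/C\}$ proves the proposition, and with it Theorem~\ref{t_pi}.
\end{proof}

\subsection{Proof of auxiliary Lemma~\ref{l_block} and Lemma~\ref{l_average}}\label{ss_aux}

Both proofs use Peetre's inequality $\langle\xi+p\rangle^{-s}\le2^{s/2}\langle p\rangle^{s}\langle\xi\rangle^{-s}$, valid for $s\ge0$.

\begin{proof}[Proof of Lemma~\ref{l_block}]
Fix $\zeta\in C_c^\infty(\R^2)$ that equals $1$ on a disk centered at the origin containing both $\supp\chi$ and $\supp\chi-\supp\chi$. Let $\kappa(z)=|z|^\beta\zeta(z)$. The function $\kappa_0(z)=|z|^\beta(\zeta(z)-\zeta(2z))$ is smooth with compact support, and $\kappa(z)=\sum_{j\ge0}2^{-j\beta}\kappa_0(2^jz)$. Hence
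\[
|\hat\kappa(\xi)|\lesssim\sum_{j\ge0}2^{-j(2+\beta)}\langle2^{-j}\xi\rangle^{-5}\lesssim\langle\xi\rangle^{-2-\beta}.
\]
By Fourier inversion and the Cauchy--Schwarz inequality, all complex $v,v'\in L^1(\R^2)$ satisfy
\begin{equation}\label{e_kappa}
\left|\iint\kappa(x-y)v(x)v'(y)\,dx\,dy\right|\lesssim\nrm{v}\,\nrm{v'} .
\end{equation}

The function $\eta(x,y)\zeta(x-a)\zeta(y-a)$ is supported in a set of bounded volume. Integrating by parts eight times in its Fourier transform, we can write it as
\[
\iint c(p,p')\,e^{ip\cdot x+ip'\cdot y}\,dp\,dp',\qquad|c(p,p')|\lesssim\|\eta\|_{C^8}\,(1+|p|+|p'|)^{-8},
\]
uniformly in $a$. Let $v_p(x)=e^{ip\cdot x}\chi_a(x)u(x)$. By the choice of $\zeta$, the integral in the lemma equals
\[
\iint c(p,p')\left(\iint\kappa(x-y)v_p(x)v_{p'}(y)\,dx\,dy\right)dp\,dp' .
\]
Peetre's inequality gives $\nrm{v_p}\lesssim\langle p\rangle^{1+\beta/2}\nrm{\chi_au}$. By~\eqref{e_kappa}, the last display is therefore bounded by a constant times
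\[
\|\eta\|_{C^8}\,\nrm{\chi_au}^2\iint(1+|p|+|p'|)^{-6+\beta}\,dp\,dp' .
\]
This integral over $\R^4$ is finite because $\beta<2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l_average}]
For fixed $\xi$, the function $a\mapsto\widehat{\chi_au}(\xi)$ is the convolution of $\chi(-\,\cdot)$ with $e^{-i\xi\cdot x}u(x)$. Plancherel's theorem in the variable $a$ gives
\[
\int|\widehat{\chi_au}(\xi)|^2\,da=\frac1{(2\pi)^2}\int|\hat\chi(\xi-\xi')|^2\,|\hat u(\xi')|^2\,d\xi' .
\]
We multiply by $\langle\xi\rangle^{-2-\beta}$, integrate in $\xi$, and apply Peetre's inequality. This yields
\[
\int\nrm{\chi_au}^2\,da\lesssim\nrm u^2\int|\hat\chi(p)|^2\langle p\rangle^{2+\beta}\,dp\lesssim\nrm u^2 . \qedhere
\]
\end{proof}

\section{Proof of Theorem~\ref{t_main}: Poincar\'e inequality implies uniqueness}\label{s_unique}

From now on $V(x)=|x|^2$, and $\E$ denotes expectation under $\mu_N$. A function on $\cX$ is also regarded as a function on $\Sigma\times\cX$.

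\subsection{Uniqueness of the minimizer}

The PI for the perturbed measures gives exponential concentration of the empirical field. On the other hand, every minimizer is seen with a probability that is not exponentially small. That concentration rules out a second equilibrium state is familiar for lattice systems (see for example~\cite{CMRU}).

Fix $F\in\cS$ and let $b$ be the indicator function of $D_N$, so that $A_b(X_N)=\pi N\,\cE_N(F)$. Removing a particle at $x$ changes $F(\theta_aX_N)$ only if $a\in B(x,r)$. Hence it changes $A_b$ by at most $M=2\pi r^2\|F\|_\infty$, and $\Gamma(A_b)(X_N)\le M^2N$. Theorem~\ref{t_pi} gives, for $|t|\le t_0$,
\[
\frac{d^2}{dt^2}\log\E\big[e^{tA_b}\big]=\var_{\mu_{N,t}}(A_b)\le M^2N .
\]
Integrating twice, we find $\E[e^{t(A_b-\E A_b)}]\le e^{M^2t^2N/2}$ for $|t|\le t_0$. By Markov's inequality, for each $\varepsilon>0$ there is $c>0$, independent of $N$, such that
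\begin{equation}\label{e_conc}
\mu_N\big(|\cE_N(F)-\E[\cE_N(F)]|\ge\varepsilon\big)\le2e^{-cN}.
\end{equation}

By Theorem~\ref{t_LS}(a), the functional $\cF_\beta$ has a minimizer. Let $P$ be any minimizer. Then $\lambda\otimes P$ is a zero of the rate function in Theorem~\ref{t_LS}(b). Since $F$ is bounded and continuous, the condition $|Q(F)-P(F)|<\varepsilon$ defines an open neighborhood of $\lambda\otimes P$. The large deviation lower bound gives
\begin{equation}\label{e_lower}
\mu_N\big(|\cE_N(F)-P(F)|<\varepsilon\big)\ge e^{-o(N)} .
\end{equation}
For large $N$, the event in~\eqref{e_lower} is too likely to be contained in the event in~\eqref{e_conc}. Therefore $|\E[\cE_N(F)]-P(F)|<2\varepsilon$ for large $N$, that is,
\[
P(F)=\lim_{N\to\infty}\E[\cE_N(F)] .
\]
The right side does not depend on $P$, and $\cS$ determines point processes. So there is exactly one minimizer $P_\beta$.

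Suppose that $P_\beta=\frac12(P'+P'')$ with $P'$ and $P''$ stationary. Since $\cF_\beta$ is affine, both are minimizers, and so both equal $P_\beta$. Thus $P_\beta$ is extremal among stationary processes, which means that it is ergodic.

The rate function now has the single zero $\lambda\otimes P_\beta$. Hence $\cE_N$ converges to it in probability, and
\begin{equation}\label{e_mean}
\E[\cE_N]\longrightarrow\lambda\otimes P_\beta\qquad\text{weakly.}
\end{equation}
The measure $\mu_N$ and the disk $D_N$ are invariant under rotations, and $R_\varphi\theta_a=\theta_{R_\varphi a}R_\varphi$. So the $\cX$-marginal of $\E[\cE_N]$ is invariant under rotations, and so is its limit $P_\beta$.

\subsection{Convergence at individual points}

It remains to prove~\eqref{e_local}. Far from the origin, a small rotation acts locally as a translation in the tangential direction. We may therefore average along a tangential segment at almost no cost, and an ergodic process is ergodic along almost every direction (cf.~\cite{PS}).

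Let $F\in\cS$. After subtracting a constant we may assume that $P_\beta(F)=0$. We identify $\R^2$ with $\mathbb C$ and write $e(a)=ia/|a|$. For $\ell\ge1$ and a unit vector $e$, set
\[
F_{\ell,e}=\frac1\ell\int_0^\ell F\circ\theta_{se}\,ds .
\]

Let $a\ne0$, $0\le s\le\ell$ and $\varphi=s/|a|$. If one of the two points $\theta_aR_{-\varphi}y$ and $\theta_{a+se(a)}y$ lies in $B_r$, then $|y-a|\le r+\ell$. For such $y$, the distance between the two points is
\[
\big|(e^{-i\varphi}-1)(y-a)+(e^{-i\varphi}-1+i\varphi)a\big|\le\frac{\ell(r+\ell)+\ell^2}{|a|}.
\]
The functions $\Phi$ and $f_j$ in~\eqref{e_S} are Lipschitz, and $R_{-\varphi}X_N$ has the same law as $X_N$. Averaging over $s$, we obtain
\begin{equation}\label{e_tangent}
\big|\E[F(\theta_aX_N)]-\E[F_{\ell,e(a)}(\theta_aX_N)]\big|\le\frac{C_\ell}{|a|}\,\E\big[X_N(B(a,r+\ell))\big],
\end{equation}
with $C_\ell$ independent of $a$ and $N$. There are $N$ particles and $|D_N|=\pi N$. So the average over $a\in D_N$ of $X_N(B(a,r+\ell))$ is at most $(r+\ell)^2$. We use~\eqref{e_tangent} for $|a|\ge N^{1/4}$ and the boundedness of $F$ for $|a|<N^{1/4}$. This shows that the left side of~\eqref{e_tangent} tends to zero on average over $D_N$.

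The function $(x,X)\mapsto|F_{\ell,e(x)}(X)|$ is bounded, and it is continuous outside the null set $\{x=0\}$. Hence~\eqref{e_mean} gives
\begin{equation}\label{e_limsup}
\limsup_{N\to\infty}\frac1{|D_N|}\int_{D_N}\big|\E[F(\theta_aX_N)]\big|\,da\le\int P_\beta\big(|F_{\ell,e(x)}|\big)\,\lambda(dx).
\end{equation}
Let $\sigma$ be the spectral measure of $F$, defined by $P_\beta(F\cdot F\circ\theta_a)=\int e^{i\xi\cdot a}\sigma(d\xi)$. Since $P_\beta$ is ergodic and $P_\beta(F)=0$, we have $\sigma(\{0\})=0$. By the Cauchy--Schwarz inequality, the square of the right side of~\eqref{e_limsup} is at most
\[
\iint\left|\frac1\ell\int_0^\ell e^{is\,\xi\cdot e(x)}\,ds\right|^2\lambda(dx)\,\sigma(d\xi).
\]
For each $\xi\ne0$ we have $\xi\cdot e(x)\neq0$ for $\lambda$-almost every $x$. By dominated convergence, the last display tends to zero as $\ell\to\infty$. This proves~\eqref{e_local} and completes the proof of Theorem~\ref{t_main}.

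\section{Proof of Theorem~\ref{t_decay}: Poincar\'e inequality implies decay of correlations}\label{s_decay}

\subsection{The Poincar\'e inequality in infinite volume}

Let $G\in\cS$, and let $P_N$ be the $\cX$-marginal of $\E[\cE_N]$. We apply~\eqref{e_pi} with $t=0$ to $G\circ\theta_a$ and average over $a\in D_N$. This gives
\begin{equation}\label{e_avg_pi}
P_N(G^2)-\frac1{|D_N|}\int_{D_N}\big(\E[G(\theta_aX_N)]\big)^2\,da\le P_N\big(\Gamma(G)\big).
\end{equation}
By~\eqref{e_mean} and~\eqref{e_local}, the left side converges to $\var_{P_\beta}(G)$.

The function $\Gamma(G)$ is continuous on $\cX$, and $\Gamma(G)(X)\le\langle\psi,X\rangle$ for some nonnegative $\psi\in C_c(\R^2)$. Counting particles as before, and using that $P_\beta$ has intensity $1/\pi$, we have
\[
P_N(\langle\psi,\cdot\rangle)\le\frac1\pi\int\psi\,dx=P_\beta(\langle\psi,\cdot\rangle).\]
Fatou's lemma for the nonnegative continuous function $\langle\psi,\cdot\rangle-\Gamma(G)$ now gives $\limsup_NP_N(\Gamma(G))\le P_\beta(\Gamma(G))$. Together with~\eqref{e_avg_pi}, this proves~\eqref{e_pi_inf}.

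In the rest of this section, variances and covariances refer to $P_\beta$. We use~\eqref{e_pi_inf} in the following form. Suppose that $G\in\cS$ and that $g\in C_c(\R^2)$ satisfies
\begin{equation}\label{e_g}
|G(Y+\delta_y)-G(Y)|\le g(y)\qquad\text{for all }Y\in\cX\text{ and }y\in\R^2 .
\end{equation}
Then
\begin{equation}\label{e_pi_g}
\var(G)\le\frac1\pi\int g^2\,dy .
\end{equation}
For $G$ of the form~\eqref{e_S} one can take $g=\|\nabla\Phi\|_\infty|(f_1,\dots,f_k)|$, which is supported in $B_r$. Applying~\eqref{e_pi_g} to $n\tanh(\langle f,X\rangle/n)$ and letting $n\to\infty$, we get $\var(\langle f,X\rangle)\le\frac1\pi\int f^2$ for all $f\in C_c^\infty(\R^2)$. In particular, $X(B_r)\in L^2(P_\beta)$.

\subsection{A directional Poincar\'e inequality and conclusion of the proof}

The following statement is a loose analogue of the directional PI of~\cite{HM}. It bounds the correlation of a random variable with a whole family of blocks in terms of how much the blocks overlap.

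\begin{prop}\label{p_directional}
Let $G\in\cS$ and let $g$ satisfy~\eqref{e_g}. Let $\Omega$ be a compact interval or a closed disk, and let $(T_\omega)_{\omega\in\Omega}$ be a continuous family of rigid motions. Define the overlap
\[
\Theta=\sup_{y\in\R^2}\int_\Omega g(T_\omega y)\,d\omega .
\]
Then for every $Z\in L^2(P_\beta)$,
\[
\int_\Omega\cov(Z,G\circ T_\omega)^2\,d\omega\le\frac{\Theta\,\|g\|_{L^1}}{\pi}\,\var(Z).
\]
\end{prop}

\begin{proof}
Let $b$ be a continuous function on $\Omega$ and let $G_b=\int_\Omega b(\omega)\,G\circ T_\omega\,d\omega$. The Riemann sums of this integral belong to $\cS$ and converge to $G_b$ pointwise and boundedly. They satisfy~\eqref{e_g} with $g(y)$ replaced by the corresponding Riemann sums of $|b(\omega)|g(T_\omega y)$. The latter converge uniformly in $y$ and are supported in a fixed compact set. Passing to the limit in~\eqref{e_pi_g} and then using the Cauchy--Schwarz inequality, we obtain
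\begin{align*}
\var(G_b)&\le\frac1\pi\int\left(\int_\Omega|b(\omega)|\,g(T_\omega y)\,d\omega\right)^2dy\\
&\le\frac\Theta\pi\int\int_\Omega b(\omega)^2g(T_\omega y)\,d\omega\,dy=\frac{\Theta\,\|g\|_{L^1}}\pi\int_\Omega b^2\,d\omega .
\end{align*}
Now choose $b(\omega)=\cov(Z,G\circ T_\omega)$, which is continuous by dominated convergence. Then
\[
\left(\int_\Omega b^2\,d\omega\right)^2=\cov(Z,G_b)^2\le\var(Z)\var(G_b),
\]
and the claim follows from the two displays.
\end{proof}

We now prove~\eqref{e_decay}. Let $r$ be a radius that serves for both $F$ and $G$, and take $g$ supported in $B_r$. First let $T_x=\theta_x$ for $x\in\Omega=B_\rho$. Then $\Theta\le\|g\|_{L^1}$ for every $\rho$. Proposition~\ref{p_directional} with $Z=F$ and $\rho\to\infty$ gives the first bound in~\eqref{e_decay}.

For the second bound we may assume that $|x|>r$. We average over the positions of the block on the circle of radius $|x|$, that is, we take $T_\varphi=\theta_xR_\varphi$ for $\varphi\in[0,2\pi]$. For any $y$, the angles $\varphi$ with $R_\varphi y\in B(x,r)$ form a set of measure at most $2\arcsin(r/|x|)\le\pi r/|x|$. Therefore
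\begin{equation}\label{e_overlap}
\Theta\lesssim\frac1{|x|}.
\end{equation}
Define
\[
\gamma(\varphi)=\cov(F,G\circ T_\varphi)=\cov(F\circ R_{-\varphi},G\circ\theta_x),
\]
where the second equality uses the rotation invariance of $P_\beta$. In the second expression the rotation acts on $F$, which is supported near the origin. So differentiating in $\varphi$ does not produce a factor $|x|$. More precisely, let $F'=\frac{d}{d\varphi}F\circ R_{-\varphi}\big|_{\varphi=0}$. By~\eqref{e_S}, we have $|F'\circ R_{-\varphi}(X)|\lesssim X(B_r)$ uniformly in $\varphi$, and $X(B_r)\in L^2(P_\beta)$. Hence $\gamma$ is continuously differentiable, with
\[
\gamma'(\varphi)=\cov(F'\circ R_{-\varphi},G\circ\theta_x)=\cov(F',G\circ T_\varphi).
\]
We apply Proposition~\ref{p_directional} with $Z=F$ and with $Z=F'$. By~\eqref{e_overlap},
\[
\gamma(0)^2\le\frac1{2\pi}\int_0^{2\pi}\gamma^2\,d\varphi+2\int_0^{2\pi}|\gamma\gamma'|\,d\varphi\lesssim\frac1{|x|}.
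\]
Since $\gamma(0)=\cov(F,G\circ\theta_x)$, this is the second bound in~\eqref{e_decay}. Finally, $\cS$ is dense in $L^2(P_\beta)$ and translations act isometrically on this space. Hence the covariance tends to zero as $|x|\to\infty$ for all $F,G\in L^2(P_\beta)$. Thus $P_\beta$ is mixing, and the proof of Theorem~\ref{t_decay} is complete.

\end{document}
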